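\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,tikz}

\newcommand{\brac}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{remark}{\par\smallskip\noindent\textbf{Remark.}\ }{\par\smallskip}
\newenvironment{Def}{\par\smallskip\noindent\textbf{Definition.}\ }{\par\smallskip}
\newenvironment{Proof}{\par\smallskip\noindent\textit{Proof: }}{\hfill$\Box$\par\smallskip}

\begin{document}
\title{Mutation and the crossing number of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct prime knots which are Conway mutants and have different
crossing numbers. The lower bound comes from the state circles and chords
of diagrams which nearly attain the extreme states bound for the bracket
polynomial.
\end{abstract}

\section*{Introduction}

A mutation of a knot removes a ball whose boundary meets the knot in four
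points, and puts it back after a half turn which exchanges these points in
pairs. It is an old question whether mutants must have the same crossing
number. They do if one of them is alternating, by work of Menasco \cite{Men}
together with the minimality of reduced alternating diagrams \cite{K}. The
question arises whenever mutants are tabulated, as in \cite{St,GLTZ}. One
difficulty is that mutants share their Jones, Homfly and Kauffman
polynomials, and even their coloured Jones polynomials \cite{MT}, so that no
bound read directly from these can separate them.

In this paper we show that the answer is no. \emph{There are infinitely many
pairs of prime knots, related by a single mutation, whose crossing numbers
differ.} With $r$ mutations the difference can be made at least $r$
(theorem \ref{main}).

Our starting point is the work of Bae and Morton \cite{BM}. They study the
extreme terms of the bracket polynomial of an arbitrary diagram through the
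circles of its two extreme states and the way in which chords alternate on
them, and they express the resulting bound by means of Turaev's states
surface \cite{T}. We use this description in the opposite direction. For a
knot containing long pretzel tangles, the degrees of the polynomial almost
determine the numbers of extreme state circles in an unknown minimal
diagram. They also bound the genus of its states surface, and so limit the
alternation of chords. With the help of Fox colourings we deduce that part
of each pretzel tangle can be seen in every minimal diagram.

This turns the problem into one about drawings of graphs. Here we borrow
the use of linking numbers and repeated components from de Mesmay, Schaefer
and Sedgwick \cite{DSS}, and the device of overlaying two weighted graphs in
a disc from Cabello and Mohar \cite{CM}. The effect of long twists on the
crossing number has been studied asymptotically by Baker and Motegi
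\cite{BaMo}; we need control to within a single crossing. At the end we show
that the same method disproves a conjecture of Freedman and He \cite{FH}.

\section{The extreme states of a minimal diagram}

We follow the notation of \cite{BM}. Let $D$ be a connected diagram with $c$
crossings, and let $s_A$ and $s_B$ be its extreme states, with $|s_A|$ and
$|s_B|$ circles. Each split crossing is recorded by a chord. Then \cite{K}
\begin{equation}\label{ext}
\max\deg\brac D\le c+2|s_A|-2,\qquad \min\deg\brac D\ge -c-2|s_B|+2 .
\end{equation}
Write $H_A$ and $H_B$ for the graphs whose vertices are the circles of these
states and whose edges are the chords. Attaching a disc to the projection
graph along every circle of $s_A$ and $s_B$ gives the closed orientable
\emph{states surface} $F$, in which $H_A$ and $H_B$ are dual graphs
\cite{T}. The cycle space of $H_A$ has dimension $\beta=c-|s_A|+1$, and
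$2g(F)=\beta+1-|s_B|$.

\begin{Def}
Let $p$ be an odd prime. A \emph{column} is the vertical twist of $p$
crossings whose $B$-state consists of two vertical arcs. A \emph{row} of
length $\ell$ is the horizontal sum of $\ell$ columns, and a \emph{double
column} is a row of length $2$. To \emph{delete} a column is to replace it
by two horizontal arcs.
\end{Def}

Orient both strings of a row from left to right. Every crossing is then
positive and involves both strings. A row connects its ends like a single
crossing if its length is odd, and like the oriented splitting of a crossing
if its length is even.

For sections 1--3, fix a connected oriented link diagram with $q$ crossings,
the \emph{template}, and a prime $p>2q$. Replace $m\ge1$ of its positive
crossings by rows, each of length at least $R>2q$, with $n$ columns in all.
Suppose that the result $D_0$ is a diagram of a knot $K$. Let $D$ be
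\emph{any minimal diagram} of $K$, so that $c\le pn+q$, and let $c_-$ be the
number of its negative crossings.

We call a quantity \emph{bounded} if it has an upper bound depending only on
$p$ and $q$. \emph{Almost all} means all but a bounded number. We think of
$R$ as very large.

\begin{lemma}\label{counts}
For the diagram $D$, the quantities $c_-$, $\beta-n$, $n-|s_B|$ and $g(F)$
are bounded.
\end{lemma}

\begin{Proof}
Put $\delta=-A^2-A^{-2}$, and write $[0]$ and $[\infty]$ for the pairs of
horizontal and vertical arcs. The bracket of a column is
$w[0]+A^{-p}[\infty]$, where $w=((-A^3)^p-A^{-p})/\delta$ has degrees from
$2-p$ to $3p-2$. That of a row of length $\ell$ is
\[w^\ell[0]+z_\ell[\infty],\qquad
z_\ell=\bigl((w+\delta A^{-p})^\ell-w^\ell\bigr)/\delta ,\]
where $z_\ell$ has degrees from $2-\ell(p+2)$ to $\ell(3p-2)-(4p-2)$.

Expand $\brac{D_0}$ at every row. Each term is a product of these
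coefficients with the bracket of a partial splitting of the template. Such a
bracket is non-zero, as one sees at $A=1$, and has degrees between $-3q$ and
$3q$. Since $4p-2$ and $4R-2$ exceed $6q$, the term using $[0]$ throughout
has strictly the highest degree, and the term using $[\infty]$ throughout
has strictly the lowest. Hence
\[\max\deg\brac{D_0}\ge n(3p-2)-3q,\qquad
\min\deg\brac{D_0}\le -n(p+2)+5q .\]
The writhe of $D_0$ is within $q$ of $pn$, and that of $D$ is $c-2c_-$.
Correcting for the writhes and applying (\ref{ext}) to $D$ gives
\begin{equation}\label{two}
\beta\le n+3c_-+3q,\qquad |s_B|\ge n+3c_-+1-6q .
\end{equation}

Every knot diagram satisfies $|s_B|-c_--1\le-\sigma(K)$, where $\sigma$ is
the signature \cite[section 5]{DL}. Each column of $D_0$ contains $p-1$
Seifert circles, so $|\sigma(K)|\le 2g(K)\le n+q$. With (\ref{two}) this
gives $2c_-\le7q$. The other claims now follow from (\ref{two}); in
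particular $2g(F)\le 9q$.
\end{Proof}

\section{Colourings and state circles}

A \emph{colouring} assigns an element of ${\bf Z}/p$ to each edge of the
projection graph, so that at each crossing the two over edges have the same
colour, which is the mean of the colours of the under edges. Colourings form
a vector space, which depends only on the knot. In a column the two top
colours may be chosen freely, and they reappear unchanged at the bottom. A
row of length $\ell$ therefore carries $\ell-1$ independent colourings which
vanish on its four ends. So the colourings of $K$, modulo constants, have
dimension at least $n-m$.

\begin{lemma}\label{rank}
The Laplacian matrix of $H_B$, with loops ignored, has bounded rank over
${\bf Z}/p$.
\end{lemma}

\begin{Proof}
Orient $F$, and direct each edge of the projection graph so that its
$A$-disc is on the left. All the extreme state circles become directed
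cycles. At a crossing $x$, one pair of opposite edges is incoming and the
other is outgoing. Given a colouring, name the incoming colours $a_1,a_2$
and the outgoing colours $b_1,b_2$, so that the $A$-circles have corners
$a_1\to b_1$ and $a_2\to b_2$ at $x$. The $B$-circles have corners
$a_1\to b_2$ and $a_2\to b_1$. Call the change of colour at a corner its
\emph{jump}. Since $a_1+a_2=b_1+b_2$, the jumps at the two ends of any chord
cancel. The jumps round any circle also sum to zero.

Direct the edge $x$ of $H_A$ away from the corner $a_1\to b_1$, and put
$y_x=b_1-a_1$. Then $y$ lies in the cycle space of $H_A$, and vanishes only
for a constant colouring. The boundary of the disc of a $B$-circle $v$ gives
another cycle $z_v$ of $H_A$. By duality, the matrix of scalar products
$z_u\cdot z_v$ is the Laplacian of $H_B$.

We claim that $y\cdot z_v=0$. Up to an overall sign, a corner $a_1\to b_2$
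of $v$ contributes $y_x$ to this product, and a corner $a_2\to b_1$
contributes $-y_x$. If the over edges are outgoing then $b_1=b_2$, and the
contribution is the jump at the corner. If they are incoming then $a_1=a_2$,
and it is minus the jump. Which case occurs is determined by the side of
$v$, in the plane, on which the chord lies. Now the jumps at those corners
of $v$ whose chords lie on one given side sum to zero. To see this, add to
them the jumps round all the $B$-circles on that side, and cancel the two
ends of every chord. This proves the claim.

The map taking a cycle of $H_A$ to its scalar products with all the $z_v$
thus has rank at most $\beta-(n-m)$, which is bounded. Its image contains
the columns of the Laplacian.
\end{Proof}

\begin{lemma}\label{double}
If $K$ is prime, then almost all crossings of $D$ lie in a family of
disjoint double columns.
\end{lemma}

\begin{Proof}
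We may assume that $H_B$ has more than two vertices, since otherwise $n$ and
$c$ are bounded. As $K$ is prime and $D$ is minimal, $D$ is a prime diagram:
no simple closed curve meeting it in two points has crossings on both sides.

\smallskip\noindent{\bf Step 1.} The graph $H_B$ is planar, since the chords
in each region of the complement of the state circles form a planar graph,
and these graphs are joined at single vertices in the pattern of a tree. So
any set of vertices has an independent subset of at least a sixth of its
size. An independent set gives a diagonal submatrix of the Laplacian. By
lemma \ref{rank}, almost all diagonal entries therefore vanish modulo $p$.

Almost all $B$-circles meet only positive crossings. The orientation of $K$
reverses at each corner of such a circle, so its degree is even. Thus at
almost every vertex the number of edges other than loops is a positive
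multiple of $2p$. On the other hand the total degree $2c$ exceeds $2p|s_B|$
by at most a bounded amount, by lemma \ref{counts}. It follows that almost
all vertices have degree exactly $2p$ and no loops, and that all degrees are
bounded. In particular, a property of almost all vertices also holds at all
neighbours of almost all vertices.

\smallskip\noindent{\bf Step 2.} Choose a bounded set of vertices whose
columns span the column space of the Laplacian modulo $p$. A vertex which is
neither in this set nor adjacent to it has zero row. So almost every vertex
has either two neighbours, each joined to it by $p$ chords, or one neighbour
joined by $2p$ chords. In the second case the neighbour cannot have degree
$2p$, as $H_B$ is connected. Hence the first case holds almost always.

\smallskip\noindent{\bf Step 3.} Suppose that the two neighbours $u,u'$ of
such a circle $v$ lie on opposite sides of it. If the chords to $u$ and to
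$u'$ end on complementary arcs of $v$, then a curve which follows each arc
on the side free of chords meets $D$ in just two points, contradicting
primeness. So two chords to $u$ alternate round $v$ with two chords to $u'$.
These form two cycles in $F$ which cross exactly once. Vertices at mutual
distance at least $3$ give disjoint pairs of cycles, and $F$ contains at
most $g(F)$ such pairs. Since the degrees and $g(F)$ are bounded, almost all
circles have all their chords on one side, and so bound faces of $D$.

\smallskip\noindent{\bf Step 4.} Let $u$ and $v$ be adjacent circles which
bound faces and have two neighbours each, as in step 2. Their $p$ common
chords cut the annulus between them into $p$ regions. The other neighbour of
$v$ lies in one of these. The other neighbour of $u$ must lie in the same
one, for otherwise a curve running round this region and closing up through
the face $v$ would contradict primeness. The remaining $p-1$ regions are
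then bigons, and the $p$ crossings form a column.

Thus almost every vertex is the central face of a double column. These
vertices span a union of paths in $H_B$, or a single cycle. Taking alternate
ones gives disjoint double columns, containing $p|s_B|$ crossings up to a
bounded error. Since $c-p|s_B|$ is bounded, the lemma follows.
\end{Proof}

\section{Visible columns}

It remains to match the columns found in $D$ with those of $D_0$. Regard
$S^3$ as an orbifold with cone angle $\pi$ along $K$; it is irreducible when
$K$ is prime. We use the following results of Bonahon and Siebenmann
\cite{BS}; see also \cite{BMP}.
\begin{itemize}
\item[(i)] There is a minimal family of disjoint incompressible tori and
Conway spheres which cuts the orbifold into Seifert fibred and atoroidal
pieces. It is unique up to isotopy, and any disjoint family of
incompressible Conway spheres can be isotoped off it.
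\item[(ii)] In a Seifert piece, a disjoint family of incompressible Conway
spheres is isotopic to a union of fibres, unless it is transverse to the
fibres and cuts the piece into interval bundles.
\end{itemize}
A double column is a Montesinos tangle. Its double branched cover is Seifert
fibred over the disc with two exceptional fibres of order $p\ge3$. It is
atoroidal, is not an interval bundle, and has a unique fibration up to
isotopy. The two columns are fibred neighbourhoods of the two exceptional
fibres.

\begin{theorem}\label{visible}
Suppose that $K$ is prime and that $R$ is large enough in terms of $p$ and
$q$. Then for every minimal diagram $D$ there is an isotopy from $D_0$ to
$D$ which carries one column of each row to a column of $D$, the latter
columns being disjoint. It remains an isotopy between the resulting links
when any of these columns are deleted from both diagrams.
\end{theorem}

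\begin{Proof}
First, the boundary of any double column in $K$ is incompressible. It is so
on the inside, because rows of length at least $2$ are prime tangles in the
sense of \cite{L}. If it compressed on the outside, then the outside would
be a rational tangle, perhaps with local knots. Without these local knots we
would have a knot with at most three bridges, which is non-trivial since the
double column gives it a non-constant colouring. By primeness this knot
would be $K$. But the colourings of $K$ have dimension greater than $3$.

Fix a fibration of each Seifert piece in (i). By (i) and (ii), any family of
disjoint double columns can be isotoped to be a union of fibres of these
pieces, each with its standard fibration. Do this for the family in $D$ from
lemma \ref{double}. Do it also for a family in $D_0$ which has
$\lfloor R/2\rfloor$ members in each row. Every column of either family is
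now a neighbourhood of an exceptional fibre of the same fibration.

Fix a row of $D_0$. Its chosen double columns support a space of colourings
of dimension $\lfloor R/2\rfloor$ which are zero outside them. The
colourings which are constant on every chosen column of $D$ form a space of
bounded dimension, since their jumps vanish at almost all crossings. So some
colouring in the first space is non-constant on some chosen column $Z$ of
$D$. Regard a colouring as a homomorphism from the knot group to the
dihedral group of order $2p$. To be constant on a tangle means that the
group of the tangle has image of order $2$; this property is preserved by
isotopy and passes to smaller tangles. The exceptional fibre of $Z$
therefore cannot be disjoint from the chosen double columns of the row, so
it is the exceptional fibre of one of their columns. An isotopy preserving
fibres now matches the two neighbourhoods, simultaneously for all rows.

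Finally, on the boundary of a column the fibres have slope $\infty$ and the
tangle has slope $1/p$. Since $p\ge3$, the only slope at distance one from
both is $0$. So the deletion of a column is determined by the fibration, and
is respected by the isotopy.
\end{Proof}

\section{Links with plates}

\begin{Def}
A \emph{link with plates} $\Gamma$ is an oriented link $L$ together with
disjoint discs, the \emph{plates}, each meeting $L$ in at least three
disjoint arcs which lie properly in the disc. The arcs of $L$ outside the
plates are the \emph{edges}. We require that every component meets a plate,
and that plates and edges form a connected graph. In a \emph{diagram} of
$\Gamma$ the plates lie flat and are free of crossings.

A \emph{layout} of $\Gamma$ is a diagram of $L$, divided into arcs in the
same pattern as $L$ is, together with disjoint discs in the projection
sphere, one for each plate. The arcs corresponding to edges must avoid the
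interiors of the discs, and end on their boundaries in the same cyclic
orders as in $\Gamma$, up to reversal at each disc. No condition is put on
the other arcs.
\end{Def}

Given a diagram of $\Gamma$ and an integer $k\ge0$, we build a knot as
follows. In a thin annulus round each plate the ends of the edges appear as
radial \emph{spokes}. Add $2k+3$ concentric circles, each crossing every
spoke once. They bound $2k+2$ \emph{layers}. In every layer, and for every
pair of adjacent spokes, add a \emph{clip}: a small simple closed curve
crossing each of the two spokes twice and nothing else. Call the circles and
clips \emph{rings}. Orient them in any way, and make all the new crossings
positive. This is our template.

Now replace every new crossing by a row. If the result is a knot we call it
a \emph{$k$-decoration} of $\Gamma$. We can always arrange this, by using
rows of even length at a set of new crossings which joins up the components
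as a tree, and rows of odd length elsewhere. If the diagram of $\Gamma$ has
$N$ crossings and there are $n$ columns, then clearly $c(K)\le pn+N$.

\begin{lemma}\label{prime}
Suppose that the graph of $\Gamma$ cannot be disconnected by removing two
edges, and that every edge lies on a cycle which does not cross itself in
the diagram. Then every decoration $K$ with rows of length at least $2$ is
prime.
\end{lemma}

\begin{Proof}
Shrink each row to a point, to get a spatial graph $G$. Suppose that two
edges form a cut of $G$. If one lies on a ring then both do, whereas $G$
stays connected when all edges of one ring are removed. So each ring lies on
one side of the cut. The rings round a plate are joined to each other by at
least four paths along the spokes, and so all lie on the same side. We would
then have a cut of $\Gamma$, contrary to hypothesis. Also every edge of $G$
lies on an unknotted cycle, and so contains no local knot. Hence any sphere
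meeting $G$ in two points of its edges bounds a ball containing just an
unknotted arc.

In particular the sphere round each row is incompressible on the outside,
since a compression would show that $G$ has only one vertex. The rows
themselves are prime tangles. Take a sphere meeting $K$ in two points, and
meeting the spheres round the rows in as few curves as possible. An
innermost disc with at most one puncture could be removed by an isotopy, so
there are no such curves. The sphere therefore lies in a row or outside all
the rows, and in either case cuts off an unknotted arc.
\end{Proof}

\begin{theorem}\label{layout}
Fix $\Gamma$ and $k$. Let $K$ be a prime $k$-decoration of $\Gamma$ with $n$
columns, where $p$ is large enough and the rows are long enough in terms of
$p$. If $c(K)\le pn+k$ then $\Gamma$ has a layout with at most $c(K)-pn$
crossings.
\end{theorem}

\begin{Proof}
Apply theorem \ref{visible} to a minimal diagram $D$, and call the balls
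containing the matched columns \emph{marks}. Delete the marked column of
every row of even length, from both $D_0$ and $D$. We get diagrams $D_0^*$
and $D^*$ of the same link, which consists of $L$ and the rings.

For a ring $O$ let $\lambda(O)$ be twice its linking number with $L$. This
is the number of crossings on $O$ in $D_0^*$. In $D^*$ the ring crosses $L$
at least $\lambda(O)$ times, and in the case of equality all these crossings
are positive. Now
\[c(D^*)-\sum_O\lambda(O)=c(K)-pn\le k .\]
The left side counts the crossings of $L$ with itself, the crossings of
rings with rings, and the surplus crossings of rings with $L$. Erasing the
rings thus leaves a diagram $E$ of $L$ with at most $c(K)-pn$ crossings.

Fix a plate. In each layer, call the part of a spoke between its marks on
the two bounding circles a \emph{stretch}. Each crossing just counted
involves the clips or stretches of at most two layers. So there are two
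layers in which, in $D^*$, no stretch crosses $L$ and each clip $O$ has
exactly $\lambda(O)$ crossings, all positive and all with $L$.

Let $O$ be a clip in such a layer, belonging to spokes $1$ and $2$, say.
Let $\mu_i$ and $\nu_i$ be the numbers of its crossings with the $i$th
stretch in $D_0^*$ and $D^*$. If spoke $i$ points inwards and spoke $j$
outwards, their stretches can be joined, through the marks and along the two
bounding circles, into an oriented closed curve. Computing its linking
number with $O$ in both diagrams gives $\nu_i+\nu_j=\mu_i+\mu_j$. Now
$\mu_i=0$ for $i\ne1,2$, and there are at least three spokes in each
direction. It follows that $\nu_i=0$ for $i\neq1,2$, and then that
$\nu_1=\mu_1$ and $\nu_2=\mu_2$. These positive numbers add up to
$\lambda(O)$. So in $D^*$ the clip crosses its own two stretches and nothing
else, and it contains an arc joining them which is free of crossings.

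Contract each stretch of the layer to a point. The arcs just found form a
simple closed curve which meets $E$ only in these points, and in the correct
cyclic order. We have two such curves for each plate. Use the one from the
inner layer to mark the ends of the edges. All edges leave it on the same
side, since they go on to meet the other curve. As the graph is connected,
the disc on the opposite side contains no edges and none of the curves of
other plates. These discs make $E$ a layout.
\end{Proof}

\section{The examples}

\subsection{Mutants with different crossing numbers}

We describe a link with plates $\Gamma$, shown in figure 1. The plate $P_0$
is the outside of a rectangle in the projection sphere. Inside there are
plates $S,P_1,P_2,P_3,P_4,T$, in order from west to east.

\begin{center}
\begin{tikzpicture}[scale=0.9,
 over/.style={preaction={draw=white,line width=7pt}},
 pl/.style={circle,draw,fill=white,inner sep=1pt,minimum size=7mm}]
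\draw[line width=2.5pt] (3,0)--(3,6) (7,0)--(7,6);
\draw[line width=1.4pt] (3,4)--(7,4);
\draw (0,4)--(3,4);
\draw[over] (1.5,4)--(1.5,5.2)--(10.5,5.2)--(10.5,0.8)--(1.5,0.8)--cycle;
\draw[over,line width=2.5pt] (5,0)--(5,6) (9,0)--(9,6);
\draw[over,line width=1.4pt] (5,2)--(9,2);
\draw (9,2.15)--(10.5,2.15) (9,1.85)--(10.5,1.85);
\draw[dashed] (0,0) rectangle (12,6);
\node[pl] at (1.5,4) {$S$}; \node[pl] at (10.5,2) {$T$};
\node[pl] at (3,4) {$P_1$}; \node[pl] at (5,2) {$P_2$};
\node[pl] at (7,4) {$P_3$}; \node[pl] at (9,2) {$P_4$};
\foreach \x/\b in {3/101,5/102,7/100,9/98}
 {\node[above] at (\x,6) {$100$}; \node[below] at (\x,0) {$\b$};}
\node[above] at (4,4) {$10$}; \node[above] at (8,2) {$10$};
\node[above] at (0.55,4) {$e_2$}; \node[above] at (2.25,4) {$e_1$};
\node[above] at (9.75,2.15) {$f_1$}; \node[below] at (9.75,1.85) {$f_2$};
\node[above] at (6,5.2) {$s_1$}; \node[below] at (6,0.8) {$s_2$};
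\end{tikzpicture}\\
{\bf Figure 1.}
\end{center}

Each of $P_1,\dots,P_4$ is joined to the north side by a bundle of $100$
parallel edges. They are joined to the south side by bundles of
$101,102,100,98$ edges respectively. A bundle of $10$ edges, called a
\emph{rung}, joins $P_1$ to $P_3$, crossing the north bundle of $P_2$. A
second rung of $10$ edges joins $P_2$ to $P_4$, crossing the south bundle of
$P_3$.

There are six further edges, which we call \emph{light}. The edge $e_1$ runs
east from $S$ to $P_1$, and $e_2$ runs west from $S$ to $P_0$. The edges
$f_1,f_2$ run east from $P_4$ to $T$, with $f_1$ to the north. The edges
$s_1,s_2$ join $S$ to $T$, with $s_1$ crossing the four north bundles and
$s_2$ the four south bundles. The number of crossings is
\[1000+1000+400+401=2801 .\]
Put $P_1,P_3$ and their edges at height $-1$, put $P_2,P_4$ and their edges
at height $1$, and put everything else at height $0$. The edges return to
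height $0$ just as they reach $P_0$, $S$ or $T$.

Within $S$ and $T$, join $s_i$ to $e_i$ and to $f_i$. Join $f_2$ to the
easternmost south edge of $P_4$, and this through $P_0$ to $e_2$. Join $f_1$
to the next south edge of $P_4$, this through $P_0$ to the westernmost south
edge of $P_1$, and this to $e_1$. The remaining ends on each plate come in
runs of even length, and we join them in adjacent pairs. To give $S$ and $T$
a third arc, add to each a small circle without crossings which meets it in
one arc.

Let $L_i$ be the component containing $e_i,s_i,f_i$. The components $L_1$
and $L_2$ cross just twice: $s_2$ passes over $L_1$ south of $P_1$ and under
it south of $P_4$. So their linking number is $\pm1$.

The horizontal disc between $s_1$ and $s_2$ at height $0$ meets nothing
else. A neighbourhood of this disc together with $S$, $T$ and their small
circles is a ball, whose boundary meets the link in one point of each of
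$e_1,e_2,f_1,f_2$. Let $\Gamma'$ be the result of the mutation which
exchanges $e_i$ with $f_i$, with all orientations in the ball reversed. In
$\Gamma'$ the edges $e_1,e_2$ end on $T$. The edges $f_1,f_2$ end on $S$,
where they alternate with $s_1,s_2$. The components $L_1,L_2$ use the same
edges as before. They still have linking number $\pm1$, as is clear in any
diagram which displays the ball as a tangle.

\begin{lemma}\label{flat}
Every layout of $\Gamma'$ has at least $2802$ crossings.
\end{lemma}

\begin{Proof}
Suppose that a layout has at most $2801$ crossings. Keeping only the edges
in figure 1, and shrinking the discs to points, gives a drawing of a graph.
Regard each light edge as a bundle of size one. A \emph{selection} is a
choice of one edge from every bundle. Its \emph{cost} is the sum, over
crossings between distinct chosen edges, of the product of the sizes of the
two bundles. The average cost of a selection is the number of crossings
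between different bundles, and so is at most $2801$.

We claim that every selection costs at least $2801$, and that when equality
holds and the chosen edges do not cross themselves,
\begin{itemize}
\item[($*$)] the south edges of $P_1$ and $P_4$ are uncrossed, and there is
exactly one crossing between light edges.
\end{itemize}
Cutting loops out of an edge does not increase the cost. So to prove the
claim we may take a selection of simple edges with cost at most $2801$,
drawn in the rectangle.

The north and south edges of $P_i$ form a path $V_i$ across the rectangle.
No two of these eight edges cross, since $98^2>2801$. So $V_1,\dots,V_4$ are
disjoint simple arcs in their usual order. The first rung must cross $V_2$
and the second must cross $V_3$, at a cost of at least $1000$ each. There is
no other crossing between a rung and any $V_i$, since $2000+980>2801$. The
first rung therefore leaves $P_1$ on the east of $V_1$, and by the cyclic
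order at $P_1$ the edge $e_1$ leaves on the west. In the same way $f_1$ and
$f_2$ reach $P_4$ from the east of $V_4$.

Each of the two paths $e_is_if_i$ must now cross all of $V_1,\dots,V_4$, at
a cost of at least $398$. This accounts for $2796$ and leaves at most $5$.
Hence each path crosses each $V_i$ exactly once and crosses no rung, and the
first rung crosses $V_2$ in its north edge.

Because of the rungs, a path passes $P_1$ and $P_3$ on the same side, and
passes $P_2$ and $P_4$ on the same side. If it passes north of $P_1$ then it
stays north of the first rung, and so passes north of $P_2$. Its sides at
$P_1,\dots,P_4$ are therefore one of
\[\mbox{NNNN (cost $400$)},\qquad \mbox{SNSN (cost $401$)},\qquad
\mbox{SSSS (cost $401$)}.\]
Finally, the closed curves $s_1\cup s_2$ and $f_1\cup f_2$ cross at $S$,
which is their only common vertex. They must cross again, at a cost of $1$.
So the total is at least $2801$, with equality only when both paths are of
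type NNNN and ($*$) holds. This proves the claim.

By averaging, every selection costs exactly $2801$, and every crossing of
the layout is between edges of different bundles. So ($*$) holds for every
selection. But the only edges of $L_1$ and $L_2$ are light edges and south
edges of $P_1$ and $P_4$. These components then cross at most once, which
contradicts their linking number.
\end{Proof}

\begin{remark}
The argument fails for $\Gamma$ at just one point. There the edges which
alternate with $s_1,s_2$ are $e_1,e_2$, and these do not form a closed
curve.
\end{remark}

\begin{theorem}\label{main}
For every $r\ge1$ there are infinitely many pairs of prime knots $K,K'$ such
that $K'$ is obtained from $K$ by mutations in $r$ disjoint balls, and
\[c(K')\ge c(K)+r .\]
In particular, the crossing number is not invariant under mutation.
\end{theorem}

\begin{Proof}
Take $r$ disjoint copies of the diagram of $\Gamma$. Join the plates $P_0$
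of consecutive copies by four parallel edges without crossings, forming two
new components. Call the result $\Gamma_r$, and let $\Gamma_r'$ be obtained
by mutating every copy. Put $k=2802r$, and let $K$ be a $k$-decoration of
$\Gamma_r$ with $n$ columns, so that $c(K)\le pn+2801r$.

No two edges disconnect $\Gamma_r$. Each edge other than $e_1,e_2$ and the
small loops forms a cycle without self-crossings with another edge joining
the same plates, while $e_1,e_2$ form one with a north edge of $P_1$. So $K$
is prime, by lemma \ref{prime}.

We may take the rings round $S$ and $T$ to lie inside the mutation balls.
The $r$ mutations then turn $K$ into a knot $K'$ which is a $k$-decoration
of $\Gamma_r'$ with $n$ columns, on a template independent of $p$ and of the
lengths of the rows. Mutants have homeomorphic double branched covers, and a
knot is prime exactly when this cover is prime \cite{KT}, so $K'$ is prime.

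Choose $p$ and the lengths of the rows so that theorem \ref{layout} applies
to $K'$. If $c(K')<pn+2802r$ then $\Gamma_r'$ has a layout with fewer than
$2802r$ crossings. This contains a layout of some copy of $\Gamma'$ with at
most $2801$ crossings, contrary to lemma \ref{flat}. Hence
\[c(K')\ge pn+2802r\ge c(K)+r .\]
Longer rows give colouring spaces of arbitrarily large dimension, and so
infinitely many different pairs.
\end{Proof}

These knots are very large. The proof does not decide whether a single
mutation can change the crossing number by an arbitrarily large amount.

\subsection{The asymptotic crossing number}

Let $K_1,K_2$ be disjoint curves of non-zero degrees $d_1,d_2$ in a tubular
neighbourhood of $K$. Let ${\rm ov}(K_1,K_2)$ be the least number of
crossings of $K_1$ over $K_2$ in a diagram of their union. Freedman and He
\cite{FH} define the \emph{asymptotic crossing number} ${\rm ac}(K)$ as the
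infimum of ${\rm ov}(K_1,K_2)/|d_1d_2|$, and conjecture that
${\rm ac}(K)=c(K)$; see also \cite{CKS}.

\begin{theorem}
There are prime knots with ${\rm ac}(K)\le c(K)-2$.
\end{theorem}

\begin{Proof}
In figure 1 change the sizes of the south bundles to $102,102,100,96$.
Replace $S$, $T$ and the light edges by one edge $s$ at height $0$, running
from the west side of the rectangle to the east across the north bundles.
Join the ends on each plate in adjacent pairs. This diagram has $2400$
crossings.

No layout has fewer. Otherwise, as in lemma \ref{flat}, some selection of
simple edges costs at most $2399$. The paths $V_i$ are again disjoint. Their
crossings with the rungs cost at least $2000$, and those with $s$ at least
$396$, which leaves at most $3$. So $s$ again has type NNNN, SNSN or SSSS.
These now cost $400$, $402$ and $400$, a contradiction. By lemma \ref{prime}
and theorem \ref{layout}, a suitable $2400$-decoration $K$ is prime and its
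given diagram is minimal.

Take two blackboard parallels $K_1,K_2$ of this diagram, with $K_2$ to the
south along $s$. Then $K_1$ crosses over $K_2$ exactly $c(K)$ times. Slide
the copy of $s$ in $K_2$ at height $0$ until it crosses the south bundles.
It now passes under $102+96$ strands of $K_1$ in place of $200$. So
${\rm ov}(K_1,K_2)\le c(K)-2$, with $d_1=d_2=1$.
\end{Proof}

This says nothing about the related conjecture that a satellite knot of
degree $d$ has at least $d^2c(K)$ crossings in total.

\end{document}
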